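\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\nc}{\F\langle X\rangle}
\newcommand{\ncna}{\F_{\bar A,\bar C}[X]}
\newcommand{\cna}{\F_{\bar A,C}[X]}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cut}{\operatorname{cut}}

\title{Polynomial Identity Testing Over Algebras\\ of Polylogarithmic Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Theorems of Amitsur--Levitzki type say that a nonzero noncommutative or nonassociative polynomial is detected by an algebra whose dimension is polynomial in its degree. We show that, for broad classes of polynomials, the dimension can be \emph{polylogarithmic in the size} of the computation. We prove three results.
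\begin{itemize}
\item Every multilinear identity of $N\times N$ matrices of degree $d$ requires algebraic branching programs of size $2^{\Omega(N/\log d)}$, and of size $2^{\Omega(\sqrt N)}$ whatever its degree. This is the multilinear case of a 2005 conjecture of Bogdanov and Wee, with a weaker exponent. Similar bounds hold for identities of small individual degree and for syntactically multilinear circuits.
\item One explicit algebra of dimension $O(\log^6 s)$ detects every nonzero multilinear polynomial computed by a nonassociative circuit of size $s$ and arbitrary depth.
\item Without multilinearity, a random algebra of dimension $O(\Delta\log^2 s\log^3 d)$ detects any nonzero nonassociative circuit of size $s$, degree $d$ and product depth $\Delta$.
\end{itemize}
Dimension $\Omega(\log s)$ is necessary in both nonassociative results. The conjecture of Bogdanov and Wee remains open for unrestricted individual degree.
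\end{abstract}

\section{Introduction}

Polynomial identity testing (PIT) asks whether an arithmetic circuit computes the zero polynomial. In the black-box version, the circuit can only be evaluated. If the variables commute and associate, a random point over a large field answers the question \cite{DL78,Zip79,Sch80}. Once either law is dropped, scalars satisfy relations that the variables do not, and the test has to evaluate the circuit on a larger algebra. A basic question is how small this algebra can be.

For the noncommutative ring $\nc$, the classical answer depends on the degree. By the Amitsur--Levitzki theorem \cite{AL50}, the matrix algebra $M_N(\F)$ has no polynomial identity of degree below $2N$. Bogdanov and Wee \cite{BW05} turned this into a randomized test. They conjectured that size is a much stronger obstruction: every identity of $M_N(\F)$ should require algebraic branching programs (ABPs) of size exponential in $N$. Equivalently, matrices of order $O(\log s)$ should detect every nonzero ABP of size $s$.

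The conjecture concerns \emph{all} identities at once. Nisan's method \cite{Nis91} proves that particular identities, such as the standard polynomial, are hard. The recent exponential lower bounds for general noncommutative circuits (see Raz \cite{Raz26}) also concern particular polynomials. Bounds for all identities have been found only in weaker models. Arvind, Joglekar, Mukhopadhyay and Raja \cite{AJMR19} showed that an identity has exponentially many monomials, which says nothing about ABPs. They also treated the so-called $+$-regular circuits. Lakhani and Saxena \cite{LS26} treated homogeneous circuits of constant depth. In another direction, deterministic matrix hitting points for ABPs are now known \cite{OAI26,BLM26,Lu26}, but their order is polynomial in $s$. To our knowledge, no superpolynomial lower bound was known even for all formulas computing multilinear identities.

Ramya, Mukhopadhyay and Shastri \cite{RMS25} began the same study without associativity. They considered the commutative nonassociative algebra $\cna$ and its noncommutative counterpart $\ncna$. For each, they constructed an algebra of dimension $d(d+1)^2+1$ with no identity of degree at most $d$, and they asked how far the dimension can be lowered. As long as only the degree is taken into account, it must be $\Omega(d)$.

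We take the size into account as well, and obtain polylogarithmic dimension in both settings. We do not prove the full conjecture of Bogdanov and Wee. Our matrix theorem needs small individual degree, and its exponent is smaller than conjectured. All the resulting tests are randomized.

\subsection{Our Results}

\subsubsection{Matrix identities are hard (Section \ref{sec:matrix})}

A polynomial has \emph{individual degree} at most $D$ if no variable occurs more than $D$ times in any monomial. It is \emph{multilinear} if this holds with $D=1$.

\begin{restatable}{theorem}{thmmatrix}\label{thm:matrix}
Let $f\in\nc$ be a nonzero polynomial of degree at most $d$, where $d\ge1$. In each of the following cases, $f$ is not an identity of $M_N(\F)$.
\begin{itemize}
\item[(a)] $f$ has an ABP of size $s$ and individual degree at most $D<|\F|$, and $N\ge 53D\ln(3s)\ln(2d)$.
\item[(b)] $f$ has a syntactically multilinear circuit of size $s$, and $N\ge 53\ln(3s)\ln(2d)\log(2d)$.
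\end{itemize}
\end{restatable}

Part (a) restricts only the output polynomial, and the ABP itself is arbitrary. A formula of size $s$ has an ABP of size $O(s)$, and $d$ can be taken at most $s$ in both parts. This gives the following.

\begin{corollary}\label{cor:lower}
Over any field, let $f$ be a nonzero multilinear identity of $M_N(\F)$ of degree $d$. Every ABP or formula for $f$ has size at least $2^{\Omega(N/\log d)}$ and at least $2^{\Omega(\sqrt N)}$. Every syntactically multilinear circuit for $f$ has size at least $2^{\Omega(N/\log^2 d)}$ and at least $2^{\Omega(N^{1/3})}$.
\end{corollary}

The standard identity of degree $2N$ has an ABP with $4^N$ vertices. So for identities of degree polynomial in $N$, the ABP bound is tight up to a factor $O(\log N)$ in the exponent.

The proof starts from the staircase substitution of Amitsur and Levitzki. One picks a word $w$ of $f$ and sends its $t$-th letter to the matrix unit $E_{t,t+1}$, so that no other ordering of the letters survives. We reuse the states of this staircase. Two positions need different states only if some word of $f$ agrees with $w$ up to the first position and then continues with the letter in the second. In that case we say that $w$ \emph{skips} this letter. A carelessly chosen $w$ may skip letters very often. Our main lemma finds a word that skips every letter only $O(\log s\log d)$ times. It builds the word at random, favouring letters that have already been skipped often. This reweighting is inspired by the construction of spanning paths with low crossing number by Chazelle and Welzl \cite{CW89}.

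\subsubsection{Multilinear nonassociative circuits (Section \ref{sec:multilinear})}

We define an explicit algebra $\mathbb B_N$ of dimension $4N^2$. For an algebra $A$, we write $A^+$ for the same space with the commutative product $ab+ba$.

\begin{restatable}{theorem}{thmmulti}\label{thm:multi}
Over any field, let $f$ be a nonzero multilinear polynomial of degree at most $d$, computed by a nonassociative circuit of size $s$. Let $N\ge 53\ln(3s)\ln(2d)\log(2d)$. If $f\in\ncna$, then $f$ is not an identity of $\mathbb B_N$. If $f\in\cna$, then $f$ is not an identity of $\mathbb B_N^+$.
\end{restatable}

The dimension is $O(\log^2s\log^4d)\le O(\log^6s)$. The depth is unrestricted, and the internal gates need not be multilinear. The algebra is the tensor product of a matrix algebra, which isolates an order of the leaves, and a four-dimensional algebra, which isolates a bracketing.

By the Polynomial Identity Lemma, Theorems \ref{thm:matrix} and \ref{thm:multi} give black-box tests. If all input coordinates are drawn independently and uniformly from a finite set $\Sigma\subseteq\F$, a nonzero $f$ evaluates to zero with probability at most $d/|\Sigma|$.

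\subsubsection{Nonassociative circuits of small depth (Section \ref{sec:depth})}

For shallow circuits we need no assumption on the individual degree.

\begin{restatable}{theorem}{thmdepth}\label{thm:depth}
Let $s,d\ge2$ and $\Delta\ge1$. There is a number $k=O(\Delta\log^2s\log^3d)$ with the following property. Let $f$ be a nonzero polynomial of degree at most $d$, computed by a nonassociative circuit of size $s$ and product depth at most $\Delta$. In the commutative case, assume $\operatorname{char}\F\ne2$. Draw the structure constants of a $k$-dimensional algebra (commutative if $f\in\cna$), and the coordinates of the inputs, independently and uniformly from a finite set $\Sigma\subseteq\F$. Then $f$ evaluates to zero with probability at most $2d/|\Sigma|$.
\end{restatable}

For polylogarithmic depth, the regime of the hitting sets in \cite{RMS25}, the dimension is polylogarithmic. It is polynomial in $\Delta$ even when the size and the degree are exponential in $\Delta$. The proof shows that, at each height of a monomial, polylogarithmically many distinct intermediate values suffice to keep the output nonzero.

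Theorems \ref{thm:multi} and \ref{thm:depth} cannot hold with dimension $o(\log s)$. The polynomial
\[
\sum_{\pi\in S_{k+1}}\operatorname{sgn}(\pi)\;x_{\pi(1)}\bigl(x_{\pi(2)}(\cdots(x_{\pi(k+1)}\,y))\bigr)
\]
is nonzero in both nonassociative algebras. It is alternating in $k+1$ variables, so it vanishes on every algebra of dimension at most $k$. Dynamic programming over subsets computes it in size $O(k2^k)$ and product depth $O(k)$.

\subsubsection*{Organization}
Section \ref{sec:prelim} fixes notation and collects structural facts. Section \ref{sec:matrix} proves the main lemma and the bounds for matrices. Section \ref{sec:nonassoc} treats nonassociative circuits, and Section \ref{sec:discussion} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

Let $X=\{x_1,\dots,x_n\}$. We write $\log$ for the logarithm to base two.

\begin{defn}[Monomials]
The nonconstant monomials of $\nc$ are words. Those of $\ncna$ are ordered full binary trees with leaves labeled by variables. Those of $\cna$ are unordered such trees. We write $[m]f$ for the coefficient of $m$ in $f$. The \emph{content} of a monomial is the vector in $\mathbb N^n$ that counts the occurrences of each variable. The \emph{top monomials} of $f\neq0$ are its monomials of lexicographically largest content.
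\end{defn}

\begin{defn}[Models]
A \emph{circuit} has inputs labeled by variables or scalars, sum gates, and product gates of fan-in two. Its size is the number of gates. Its \emph{product depth} is the largest number of product gates on a path. Let $X_g$ be the set of variables with a path to the gate $g$. The circuit is \emph{syntactically multilinear} if these sets are disjoint for the two children of every product gate.

An \emph{ABP} is an acyclic graph with a source, a sink, and affine forms on its edges. It computes the sum, over all source--sink paths, of the ordered product of the labels. Its size is the number of vertices.
\end{defn}

An \emph{algebra} is a vector space with a bilinear product. A polynomial is an \emph{identity} of $A$ if it vanishes under every substitution from $A$. For matrices, constants act as scalar matrices. In the nonassociative setting we adjoin a unit to interpret constants, at the cost of one more dimension. A polynomial with a nonzero constant term is detected at the origin, so all proofs assume that $f$ has no constant term.

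\begin{lemma}[Polynomial Identity Lemma \cite{DL78,Zip79,Sch80}]\label{lem:pil}
A nonzero ordinary polynomial of degree at most $d$ vanishes at a uniformly random point with coordinates in $\Sigma$ with probability at most $d/|\Sigma|$. If its individual degree is less than $|\F|$, it is nonzero at some point over $\F$.
\end{lemma}

\subsection{Removing commutativity}

As in \cite{RMS25}, we handle commutativity through the anticommutator. Define a linear map $\iota:\cna\to\ncna$ by $\iota(1)=1$, $\iota(x_i)=x_i$, and
\[
\iota(mm')=\iota(m)\iota(m')+\iota(m')\iota(m)
\]
for nonconstant monomials $m,m'$. By induction, $\iota(m)$ is a power of two times the sum of the distinct ordered trees with underlying tree $m$. The power is $1$ if $m$ is multilinear. Hence $\iota(f)\ne0$ whenever $f\ne0$, provided that $f$ is multilinear or $\operatorname{char}\F\ne2$. Moreover, evaluating $f$ on $A^+$ gives the same result as evaluating $\iota(f)$ on $A$.

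Put $\hat f=\iota(f)$ for $f\in\cna$, and $\hat f=f$ for $f\in\ncna$. In both cases it suffices to find an algebra on which $\hat f$ is nonzero.

\subsection{Structural lemmas about small computations}

The next two lemmas are forms of the rank arguments of Nisan \cite{Nis91} and of Fijalkow, Lagarde, Ohlmann and Serre \cite{FLOS21}.

\begin{lemma}\label{lem:rep}
If $f$ has a nonassociative circuit of size $s$, there are an algebra $B$ of dimension $s$, elements $b_1,\dots,b_n\in B$ and a linear form $\lambda$ on $B$ such that $[T]\hat f=\lambda(T(b))$ for every ordered tree $T$.
\end{lemma}

\begin{proof}
Let $f_g$ be the polynomial at gate $g$, and define $v_T\in\F^s$ by $v_T(g)=[T]\hat f_g$. Suppose that $T=T_1T_2$. Then $v_T(g)=0$ at inputs, and $v_T$ is additive at sum gates. At a product gate whose children $g_1,g_2$ have constant terms $\kappa_1,\kappa_2$,
\[
v_T(g)=v_{T_1}(g_1)v_{T_2}(g_2)+\kappa_1v_T(g_2)+\kappa_2v_T(g_1).
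\]
In the commutative case there is one more term, $v_{T_1}(g_2)v_{T_2}(g_1)$. By induction along the circuit, $v_T(g)$ is a bilinear form in $(v_{T_1},v_{T_2})$ that depends only on $g$. These forms define a product on $B=\F^s$. Take $b_i=v_{x_i}$, and let $\lambda$ read the output coordinate.
\end{proof}

\begin{lemma}\label{lem:contents}
\begin{itemize}
\item[(a)] If $f\in\nc$ has an ABP of size $s$, the prefixes of its top monomials have at most $s$ distinct contents.
\item[(b)] If $f$ has a nonassociative circuit of size $s$, the subtrees of the top monomials of $\hat f$ have at most $s$ distinct contents.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), the matrix $(u,v)\mapsto[uv]f$ has rank at most $s$. To see this, group the paths spelling $uv$ by the vertex reached just after the last letter of $u$, taking the source if $u$ is empty.

Let $\alpha$ be the top content. For each prefix content $\gamma$, fix a top monomial $u_\gamma v_\gamma$ in which $u_\gamma$ has content $\gamma$. The word $u_\gamma v_{\gamma'}$ has content $\alpha+\gamma-\gamma'$, so its coefficient is zero when $\gamma>\gamma'$ lexicographically. The resulting submatrix is triangular with nonzero diagonal. Its order is therefore at most $s$.

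For (b), index the rows by trees $T$ and the columns by trees $C$ with one hole. The entry is the coefficient in $\hat f$ of the tree obtained by placing $T$ in the hole of $C$. By Lemma \ref{lem:rep}, each column is a linear function of $T(b)\in B$. The rank is thus at most $s$, and the same triangular submatrix finishes the proof.
\end{proof}

\begin{lemma}\label{lem:heavy}
The leaves of a binary tree with at most $d$ leaves can be ordered so that every nonempty initial segment is the leaf set of at most $\log(2d)$ disjoint subtrees.
\end{lemma}

\begin{proof}
Use a depth-first traversal that enters the child with more leaves first. The segment ending at a leaf $z$ consists of $z$ and one subtree for each step where the path to $z$ enters a second child. Each such step at least halves the number of leaves.
\end{proof}

\section{Lower Bounds for Matrix Identities}\label{sec:matrix}

Let $\cG$ be a nonempty set of words with the same content, and let $w=w_1\cdots w_d\in\cG$. A letter $z$ is \emph{available at time $t$} if $w_1\cdots w_{t-1}z$ is a prefix of a word in $\cG$. The word $w$ \emph{skips} $z$ at time $t$ if $z$ is available then and $z\ne w_t$.

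\subsection{A word that skips every letter rarely}

In this subsection, the words of $\cG$ are orderings of a set $Y$ of $d$ distinct letters.

\begin{defn}[Covers]
Let $h\geq1$. A family $\cA$ of subsets of $Y$ \emph{$h$-covers} a word $w$ if there is a linear order on $Y$ with the following property. Every nonempty initial segment is a union of at most $h$ members of $\cA$, each of which occupies consecutive positions of $w$. The order may depend on $w$.
\end{defn}

For example, the family of all prefix sets of $\cG$ $1$-covers every word of $\cG$.

\begin{lemma}[Main lemma]\label{lem:skip}
Suppose that a family $\cA$ of at most $s$ sets $h$-covers every word of $\cG$. Then some $w\in\cG$ skips no letter more than $51h\ln(3s)\ln(2d)$ times. In particular, each letter is available at most $53h\ln(3s)\ln(2d)$ times along $w$.
\end{lemma}

\begin{proof}
Put
\[
m=\ln(3s),\qquad M=3hm,\qquad \eta=\frac1{16M+2}.
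\]
We build $w$ from left to right. Every letter starts with weight $1$, and $W_t(z)$ denotes the weight of $z$ at the start of step $t$. Let $p_t$ be the distribution on the letters available at time $t$ that is proportional to $W_t$. Draw $w_t$ from $p_t$, and then multiply the weight of every skipped letter by $1+\eta$. The process always ends with a word of $\cG$.

For $A\subseteq Y$, define
\[
\cut(A)=\sum_{t=1}^d\;\sum_{z:\ |\{w_t,z\}\cap A|=1}p_t(z).
\]
A pair separated by a union of sets is separated by one of them. So $\cut$ is subadditive under unions.

\begin{claim}\label{cl:cut}
With positive probability, $\cut(A)\le3m$ for every $A\in\cA$ that occupies consecutive positions of $w$.
\end{claim}

\begin{proof}
Let $E_t\subseteq Y$ be sets determined by $w_1,\dots,w_{t-1}$. Let $\tau$ be the first time with $w_t\in E_t$, or $d+1$ if there is none. We have
\begin{equation}\label{eq:hazard}
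\Pr\Bigl[\sum_{t<\tau}p_t(E_t)\ge m\Bigr]\le e^{-m}.
\end{equation}
Indeed, set $Z_0=1$ and $Z_t=Z_{t-1}e^{p_t(E_t)}\mathbf 1[w_t\notin E_t]$. Since $(1-p)e^p\le1$, this is a nonnegative supermartingale. The event in \eqref{eq:hazard} implies $\max_tZ_t\ge e^m$, so the maximal inequality gives \eqref{eq:hazard}.

For every $A\in\cA$, apply \eqref{eq:hazard} to two sequences:
\begin{itemize}
\item[(i)] $E_t=A$ for all $t$;
\item[(ii)] $E_t=Y\setminus A$ if $w_1\cdots w_{t-1}$ contains some but not all letters of $A$, and $E_t=\emptyset$ otherwise.
\end{itemize}
With probability at least $1-2se^{-m}=1/3$, all these sums are less than $m$.

In that event, let $A\in\cA$ occupy positions $a,\dots,b$. The times $t<a$ contribute less than $m$ to $\cut(A)$, by (i). Time $a$ contributes at most $1$. The times $a<t\le b$ contribute less than $m$, by (ii), for which $\tau=d+1$. Later times contribute nothing, because no letter of $A$ is available then. The total is at most $2m+1\le3m$.
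\end{proof}

Fix an outcome as in Claim \ref{cl:cut}, and let $\prec$ be the order supplied by the cover of $w$. By subadditivity, every initial segment of $\prec$ has cut at most $M$.

Let $y(z)$ be the final weight of $z$, and let $\Omega=\sum_zy(z)$. Let $a_t$ be the total $W_t$-weight of the letters skipped at time $t$. A letter's weight stops changing when it is chosen. Hence the available letters at time $t$ have total weight $a_t+y(w_t)$. Summing all increases in weight gives
\begin{equation}\label{eq:omega}
\Omega=d+\eta\sum_ta_t.
\end{equation}

\begin{claim}\label{cl:charge}
$\sum_ta_t\le(8M+1)\,\Omega$.
\end{claim}

\begin{proof}
If $z$ is skipped at time $t$, put
\[
q_t(z)=\begin{cases}
p_t(\{z':z'\succeq z\})&\text{if }z\succ w_t,\\
p_t(\{z':z'\preceq z\})&\text{if }z\prec w_t.
\end{cases}
\]
Otherwise put $q_t(z)=0$. In the first case, $q_t(z)$ is the contribution of time $t$ to the cut of $\{z':z'\prec z\}$. In the second, it is the contribution to the cut of $\{z':z'\preceq z\}$. Therefore $\sum_tq_t(z)\le2M$ for every $z$.

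Now fix $t$, and write $a_t=a_t^++a_t^-$ for the skipped weight above and below $w_t$ in $\prec$. Any two skipped letters on the same side of $w_t$ contribute the product of their weights to the numerator of $\sum_zW_t(z)q_t(z)$. Each skipped letter also contributes the square of its own weight. Thus
\[
\sum_zW_t(z)q_t(z)\ \ge\ \frac{(a_t^+)^2+(a_t^-)^2}{2(a_t+y(w_t))}\ \ge\ \frac{a_t^2}{4(a_t+y(w_t))}\ \ge\ \frac{a_t-y(w_t)}4 .
\]
Sum over $t$ and use $W_t(z)\le y(z)$. This gives $\frac14(\sum_ta_t-\Omega)\le2M\Omega$.
\end{proof}

By \eqref{eq:omega} and Claim \ref{cl:charge}, we have $\Omega\le d+\Omega/2$, so $\Omega\le2d$. A letter skipped $\kappa$ times therefore satisfies $(1+\eta)^\kappa\le2d$. Since $\ln(1+\eta)\ge\eta/(1+\eta)=1/(16M+3)$,
\[
\kappa\le(48hm+3)\ln(2d)\le51hm\ln(2d).
\]
Finally, a letter is available exactly $\kappa+1$ times, and $1\le2hm\ln(2d)$.
\end{proof}

\subsection{From a rarely skipping word to small matrices}

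We now allow repeated letters again.

\begin{lemma}[Folded staircase]\label{lem:stair}
Let $w\in\cG$, and suppose that every letter is available at most $N$ times along $w$. There are $c_1,\dots,c_{d+1}\in[N]$ such that the matrix units $P_t=E_{c_t,c_{t+1}}$ have the following property. If $\pi\in S_d$ is not the identity and $w_{\pi(1)}\cdots w_{\pi(d)}\in\cG$, then row $c_1$ of $P_{\pi(1)}\cdots P_{\pi(d)}$ is zero.
\end{lemma}

\begin{proof}
For $u=1,\dots,d$ in turn, choose $c_u$ different from every $c_t$ such that $t<u$ and the letter $w_u$ is available at time $t$. That letter is also available at time $u$, so at most $N-1$ values are excluded. Set $c_{d+1}=1$.

Suppose that row $c_1$ of the product is nonzero. Let $t$ be the first index with $\pi(t)\ne t$, and put $u=\pi(t)>t$. The first $t-1$ factors lead from state $c_1$ to state $c_t$, so $c_u=c_t$. But $w_1\cdots w_{t-1}w_u$ is a prefix of a word in $\cG$. Hence $w_u$ is available at time $t$, which contradicts the choice of $c_u$.
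\end{proof}

\thmmatrix*

\begin{proof}
Let $\cG$ be the set of top monomials of $f$. We may replace $d$ by their length. We first find $w\in\cG$ along which every variable is available at most $N$ times.

For (a), replace the $j$-th occurrence of a variable $x$ in each word by a new letter $(x,j)$. The words become orderings of one common set, and their prefix sets correspond to prefix contents. There are at most $s$ of these, by Lemma \ref{lem:contents}(a). Apply Lemma \ref{lem:skip} with $h=1$. Whenever $x$ is available, so is one of the at most $D$ letters $(x,j)$. Hence $x$ is available at most $N$ times.

For (b), let $Y$ be the set of variables of a top monomial, and let $\cA=\{X_g\cap Y:g\text{ a gate}\}$. Every $w\in\cG$ has a parse tree in the circuit, obtained by following one child at each sum gate and both children at each product gate. A node $g$ of this tree spells a factor of $w$. All other letters of $w$ come from siblings of the path to $g$ at product gates, and these contain no variable of $X_g$. So the letters of the factor are exactly $X_g\cap Y$.

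Deleting sum gates and constant subtrees leaves a bracketing of $w$ in which every subtree has its leaf set in $\cA$. By Lemma \ref{lem:heavy}, $\cA$ $h$-covers $w$ with $h=\log(2d)$. Lemma \ref{lem:skip} again gives the required word.

In both cases, take $P_1,\dots,P_d$ from Lemma \ref{lem:stair} and commuting indeterminates $\xi_1,\dots,\xi_d$. Substitute
\[
x\longmapsto\sum_{t:\,w_t=x}\xi_tP_t .
\]
The coefficient of $\xi_1\cdots\xi_d$ in the resulting matrix is
\[
\sum_{\pi\in S_d}\bigl([w_{\pi(1)}\cdots w_{\pi(d)}]f\bigr)\,P_{\pi(1)}\cdots P_{\pi(d)}.
\]
Only the identity permutation contributes to row $c_1$. The entry in position $(c_1,c_{d+1})$ is therefore $[w]f\ne0$. The entries of the evaluated matrix have individual degree at most $D$ in the $\xi_t$, with $D=1$ in part (b). By Lemma \ref{lem:pil}, some values $\xi_t\in\F$ give a nonzero matrix.
\end{proof}

\section{Small Algebras for Nonassociative Circuits}\label{sec:nonassoc}

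\subsection{Multilinear polynomials}\label{sec:multilinear}

\paragraph{The algebra $\mathbb B_N$.}
Let $\mathbb S$ have the basis $(\sigma,\gamma)$, where $\sigma,\gamma\in\{L,R\}$. Its nonzero products of basis elements are
\[
(L,\gamma)\cdot(R,\gamma')=(\gamma,\gamma').
\]
Define $\mathbb B_N=M_N(\F)\otimes\mathbb S$.

\begin{lemma}\label{lem:shape}
For every ordered binary tree $T$ with $d$ leaves, there are basis elements $\mathbf s_1,\dots,\mathbf s_d$ of $\mathbb S$ such that $T$ is the only bracketing of $\mathbf s_1\cdots\mathbf s_d$ with a nonzero value.
\end{lemma}

\begin{proof}
The \emph{side} of a node is $R$ if it is a right child, and $L$ otherwise. Let $\mathbf s_t=(\sigma_t,\gamma_t)$, where $\sigma_t$ is the side of leaf $t$ and $\gamma_t$ is the side of the lowest common ancestor of leaves $t$ and $t+1$. Put $\gamma_d=L$. By induction, a subtree with side $\sigma$ and rightmost leaf $t$ evaluates to $(\sigma,\gamma_t)$. In particular, $T$ has a nonzero value.

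It remains to show that a sequence of basis elements has at most one nonzero bracketing. Let $d\ge2$. In any nonzero bracketing, a leaf is a left child exactly when its first coordinate is $L$. Take two nonzero bracketings, and let $t,t+1$ be sibling leaves in the first. In the second, leaf $t$ is then a left child and leaf $t+1$ is a right child. The sibling of leaf $t$ is a subtree whose leftmost leaf is $t+1$, so it must be that leaf itself. Replace the pair by its product in both bracketings, and use induction.
\end{proof}

\thmmulti*

\begin{proof}
Let $\cG$ consist of the words read from the leaves of the top monomials of $\hat f$, and replace $d$ by their length. Let $\cA$ be the family of variable sets of subtrees of these monomials. By Lemma \ref{lem:contents}(b), $|\cA|\le s$. By Lemma \ref{lem:heavy}, $\cA$ $h$-covers every word of $\cG$ with $h=\log(2d)$.

Take $w$ from Lemma \ref{lem:skip} and $P_1,\dots,P_d$ from Lemma \ref{lem:stair}. Choose a top monomial $T$ of $\hat f$ with leaf word $w$, and take $\mathbf s_1,\dots,\mathbf s_d$ from Lemma \ref{lem:shape}. Substitute
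\[
w_t\longmapsto\xi_t\,P_t\otimes\mathbf s_t,
\]
and send all other variables to zero.

Only top monomials contribute to the coefficient of $\xi_1\cdots\xi_d$. In row $c_1$ of the matrix factor, only those with leaf word $w$ contribute. Among these, only $T$ has a nonzero $\mathbb S$-factor. Thus the coefficient is nonzero. The evaluation is multilinear in the $\xi_t$, so Lemma \ref{lem:pil} gives a nonzero value over $\F$.
\end{proof}

\subsection{Circuits of small depth}\label{sec:depth}

For an ordinary polynomial $G$ and a partition of its variables into two parts, the \emph{rank} of $G$ is the rank of its coefficient matrix. Equivalently, it is the least number of terms in a sum of products, each with one factor in each part. The next lemma is due to Forbes, Shpilka, Tzameret and Wigderson \cite{FSTW21}. We include the short proof.

\begin{lemma}\label{lem:multiple}
A nonzero multiple $G\in\F[y_1,\dots,y_q,z_1,\dots,z_q]$ of $\prod_{i=1}^q(y_i-z_i)$ has rank at least $2^q$ with respect to the partition $y\mid z$.
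\end{lemma}

\begin{proof}
Give $y^az^b$ the multidegree $a+b$. Let $G^*$ be the component of $G$ of lexicographically largest multidegree $\delta$. It is again a multiple of $\prod_i(y_i-z_i)$. Setting all $z_i=1$ merges no monomials of $G^*$, and gives a nonzero multiple of $\prod_i(y_i-1)$.

Such a multiple has at least $2^q$ monomials. Indeed, as a polynomial in $y_q$ it has at least two nonzero coefficients, and each is a multiple of $\prod_{i<q}(y_i-1)$.

For the monomials $y^az^{\delta-a}$ of $G^*$, select the rows $y^a$ and the columns $z^{\delta-a}$ of the coefficient matrix of $G$. By the maximality of $\delta$, this submatrix is triangular with nonzero diagonal.
\end{proof}

\begin{lemma}[Few distinct arguments]\label{lem:few}
Let $\F$ be infinite, and let $g$ be a nonzero multilinear form on $E^m$, where $E$ is a finite-dimensional space. Suppose that for every $j$, the rank of $g$ between its first $j$ arguments and the others is less than $2^q$. Then $g(u_1,\dots,u_m)\ne0$ for some tuple with at most $2q^2(1+\ln m)$ distinct entries.
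\end{lemma}

\begin{proof}
Identify $E$ with $\F^r$, and put $\omega(t)=(1,t,\dots,t^{r-1})$. The polynomial $G=g(\omega(t_1),\dots,\omega(t_m))$ is nonzero and obeys the same rank bounds. We fix its variables in rounds.

In one round, introduce new variables $z_1,\dots,z_q$ and scan the unfixed variables from left to right. Replace the current variable by some $z_c$ if this leaves the polynomial nonzero. If no $c$ does, leave the variable unchanged. At each moment, the rank between the $z_c$ and the scanned variables on one side, and the unscanned variables on the other, is less than $2^q$.

Suppose that $q$ consecutive unfixed variables $y_1,\dots,y_q$ are all left unchanged. Just before $y_1$ is scanned, the polynomial then vanishes under each substitution $y_i=z_c$. It is therefore divisible by $\prod_i(y_i-z_i)$. Fix all other variables to scalars that keep it nonzero. This does not increase the rank, so we contradict Lemma \ref{lem:multiple}.

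Thus, if $m'\ge q$ variables are unfixed, a round replaces at least $\lfloor m'/q\rfloor\ge m'/(2q)$ of them. End the round by fixing $z_1,\dots,z_q$ to scalars that keep the polynomial nonzero. After at most $2q\ln m+1$ rounds, fewer than $q$ variables remain, and we fix these individually. The total number of scalars used is at most $2q^2\ln m+2q$.
\end{proof}

\thmdepth*

\begin{proof}
Regard the structure constants and the input coordinates as indeterminates. Each coordinate of the evaluation is a polynomial in them of degree less than $2d$. By Lemma \ref{lem:pil}, it suffices to find one algebra of dimension at most $k$, over the algebraic closure of $\F$, on which $\hat f$ is nonzero. In the commutative case we then pass to its anticommutator algebra. So assume that $\F$ is algebraically closed.

Take $B,b_i,\lambda$ from Lemma \ref{lem:rep}. Fix a monomial $T$ of $\hat f$. Its height $H$ is at most $\Delta$, where leaves have height $0$. Put
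\[
q=\lfloor\log s\cdot\log(2d)\rfloor+1,\qquad \ell=\lceil2q^2(1+\ln d)\rceil .
\]
Let $T_j$ be the tree obtained from $T$ by contracting every maximal subtree of height at most $j$ to a leaf. Each leaf of $T_j$ remembers the height of the subtree it replaces.

\begin{claim}\label{cl:levels}
There are vectors $u_{j,c}\in B$, for $0\le j\le H$ and $c\in[\ell]$, such that:
\begin{itemize}
\item[(i)] $u_{0,c}$ lies in $E_0=\operatorname{span}\{b_i\}$, and for $j\ge1$, $u_{j,c}$ lies in
\[
E_j=\operatorname{span}\{u_{p,c'}\,u_{p',c''}:\ \max(p,p')=j-1,\ c',c''\in[\ell]\};
\]
\item[(ii)] for every $j$, the leaves of $T_j$ can be given values, each leaf of height $p$ receiving some $u_{p,c}$, so that $\lambda$ is nonzero on the value of $T_j$.
\end{itemize}
\end{claim}

\begin{proof}
We use induction on $j$. There is an assignment to the leaves of $T_j$ with nonzero output in which all leaves of height $j$ have values in $E_j$, and all lower leaves have values as in (ii). For $j=0$, this holds because $\lambda(T(b))\ne0$. For $j\ge1$, take the assignment for $T_{j-1}$ and carry out the products at the nodes of height $j$.

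Keep the lower leaves fixed. The output is then a nonzero multilinear form in the values at the leaves of height $j$, which range over $E_j$. Order these arguments by applying Lemma \ref{lem:heavy} to $T_j$. Any initial segment affects the output only through the values of at most $\log(2d)$ subtrees, and each value lies in $B$. Every prefix rank is therefore at most $s^{\log(2d)}<2^q$.

Lemma \ref{lem:few} gives an assignment with nonzero output that uses at most $\ell$ distinct vectors of $E_j$. Call these $u_{j,1},\dots,u_{j,\ell}$, padding with zeros if necessary.
\end{proof}

The tree $T_H$ is a single leaf, so $\lambda(u_{H,c})\ne0$ for some $c$. Using (i), write
\[
u_{0,c}=\sum_i\theta_{i,c}\,b_i,\qquad
u_{j,c}=\sum_{\substack{\max(p,p')=j-1\\ c',c''}}\mu^{c}_{p,c';p',c''}\;u_{p,c'}u_{p',c''}.
\]
Let $A$ have the basis $e_{j,c}$, for $0\le j\le H$ and $c\in[\ell]$. Define
\[
e_{p,c'}\,e_{p',c''}=\sum_c\mu^{c}_{p,c';p',c''}\;e_{j,c},\qquad j=\max(p,p')+1,
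\]
with the product equal to zero when $j>H$. Put $a_i=\sum_c\theta_{i,c}e_{0,c}$.

In the algebra $B\otimes A$, let $F_j=\sum_{T'}T'(b)\otimes T'(a)$, where $T'$ ranges over all monomials of height $j$. Then $F_0=\sum_ib_i\otimes a_i$, and $F_j=\sum_{\max(p,p')=j-1}F_pF_{p'}$ for $j\geq1$. By induction, $F_j=\sum_cu_{j,c}\otimes e_{j,c}$ for $j\le H$, and monomials of greater height vanish at $a$. Hence
\[
\hat f(a)=\sum_{j\le H}(\lambda\otimes\mathrm{id})(F_j)=\sum_{j,c}\lambda(u_{j,c})\,e_{j,c}\ne0 .
\]
The dimension of $A$ is at most $k:=(\Delta+1)\ell=O(\Delta\log^2s\log^3d)$.
\end{proof}

\section{Discussion}\label{sec:discussion}

Three questions remain open.

\begin{enumerate}
\item \emph{Unrestricted individual degree.} Can the factor $D$ be removed from Theorem \ref{thm:matrix}(a)? A circuit of size $s$ unfolds into a formula of size $2^{O(s)}$. A positive answer would therefore give a randomized polynomial-time test for noncommutative circuits of exponential degree.

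Removing the factor $\Delta$ from Theorem \ref{thm:depth} is at least as hard as obtaining such a polylogarithmic bound for all ABPs. Replacing each word $w_1\cdots w_d$ by $w_1(w_2(\cdots(w_dy)))$ turns an ABP into a nonassociative circuit of polynomial size, and left multiplications in a $k$-dimensional algebra are $k\times k$ matrices.

\item \emph{The exponent.} Do multilinear identities need ABPs of size $2^{\Omega(N)}$? This cannot be shown by improving Lemma \ref{lem:skip} alone, as the following example shows.

Arrange $d=b^j$ letters in a $b$-ary hierarchy of blocks. To order a block, repeat the following step $b-1$ times: choose any letter of an untouched sub-block, and follow it by the rest of that sub-block in increasing order. Then order the remaining sub-block recursively. A prefix set is determined by the current block, its finished sub-blocks, the last chosen letter and the length. So there are $s=O(2^bd^3)$ prefix sets. Every word skips its last letter $(b-1)j$ times. For $b$ close to $\log d$, this is $\Omega(\log s\log d/\log\log s)$.

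\item \emph{General associative circuits.} Theorem \ref{thm:matrix}(b) uses syntactic multilinearity to bound the number of variable sets. Can the methods of \cite{Raz26} show that every multilinear matrix identity is hard for unrestricted noncommutative circuits?
\end{enumerate}

\end{document}
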